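\documentclass[11pt]{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ta}{Theorem 1}
\newtheorem*{tb}{Theorem 2}
\newtheorem*{tc}{Theorem 3}
\newtheorem*{quoted}{Theorem}

\newcommand{\K}{{\mathbb K}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\wa}{{\mathbf a}}
\newcommand{\wb}{{\mathbf b}}
\newcommand{\wh}{{\mathbf h}}
\newcommand{\wi}{{\mathbf i}}
\newcommand{\wj}{{\mathbf j}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Simply laced buildings over number fields]{A classification of the buildings with simply laced tree diagrams over number fields}
\author{Claude}
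\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\K$ be a field which is algebraic over $\Q$ and let $M$ be a simply laced tree diagram of rank at least three, for instance $E_n$ with $n$ arbitrary. There is exactly one thick building of type $M$ whose projective planes are coordinatized by $\K$, namely the Kac-Moody building. No twinning, Moufang condition or group action is assumed. The same holds for split buildings of any connected simply laced type of rank at least three without triangles, and in this generality it fails over every other field. As an application we identify the universal covers of two families of parapolar spaces which are locally Grassmann spaces over $\K$.
\end{abstract}

\maketitle

\section{Introduction}

A point-line characterization of a Lie incidence geometry usually ends by producing a building. If the building is spherical or affine, the classification theorems of Tits then tell us what the geometry is. For the other diagrams this last step has been missing. In this paper we supply it for simply laced trees, over the fields which are algebraic over $\Q$.

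Consider, for example, a parapolar space $\Gamma$ which is locally $A_{n-1,j}(\K)$, with $j=3$ or $4$. Under hypotheses recalled below, Onofrei \cite{ono} showed that $\Gamma$ is covered by a truncation of a building with the following diagram on $n$ nodes:
\begin{center}
\begin{picture}(280,60)(0,-12)
\put(0,22){$(\;Y_{n,j}\;)$}
\put(70,25){\circle{5}}
\put(73,25){\line(1,0){15}}
\put(91,24.5){$\ldots$}
\put(107,25){\line(1,0){15}}
\put(125,25){\circle{5}}
\put(128,25){\line(1,0){34}}
\put(165,25){\circle{5}}
\put(168,25){\line(1,0){34}}
\put(205,25){\circle{5}}
\put(208,25){\line(1,0){15}}
\put(226,24.5){$\ldots$}
\put(242,25){\line(1,0){15}}
\put(260,25){\circle{5}}
\put(165,22){\line(0,-1){24}}
\put(165,-5){\circle{5}}
\put(162,33){\scriptsize ${\mathcal L}$}
\put(152,-8){\scriptsize ${\mathcal P}$}
\put(77,33){\scriptsize $j-1$ nodes}
\put(204,33){\scriptsize $n-j-1$ nodes}
\end{picture}
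\end{center}
The diagram $Y_{n,3}$ is $E_n$. For $n\geq 10$ it is neither spherical nor affine, and the question remains which buildings can occur.

Throughout, $M$ is a finite connected graph without triangles on a set $I$, with $|I|\geq 3$, regarded as a simply laced Coxeter diagram. A thick building $\Delta$ of type $M$ is {\it over} the field $\K$ if its residues of type $A_2$ are projective planes over $\K$. If $M$ has a branch node, then every thick building of type $M$ is over some field, since it has residues of type $D_4$; see \cite{tsph}. We say that $\Delta$ is {\it split} if its panels can be made into projective lines over $\K$ so that every residue of rank at most $3$ becomes a flag variety over $\K$. When $M$ is a tree this is automatic (Lemma \ref{tree}).

A building is only a set with a family of partitions. In Section $4$ we show that it nevertheless carries an algebraic structure.

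\begin{ta} Let $\K$ be algebraic over $\Q$ and let $\Delta$ be a split building of type $M$ over $\K$. The galleries of a given type starting in a given residue of rank at most $3$ are the $\K$-points of a smooth projective variety. These varieties have the compatibility properties {\rm (G.1)--(G.4)} of Section $4$.
\end{ta}

Let $\Delta_M(\K)$ denote the building of the split Kac-Moody group of type $M$ over $\K$. Our main result is proved in Section $5$.

\begin{tb} {\bf a.} Let $\K$ be algebraic over $\Q$. Every split building of type $M$ over $\K$ is isomorphic to $\Delta_M(\K)$. In particular, if $M$ is a tree, then $\Delta_M(\K)$ is the only thick building of type $M$ over $\K$.

{\bf b.} If $\K$ is not algebraic over $\Q$, then for some $M$ there is a split building of type $M$ over $\K$ which is not isomorphic to $\Delta_M(\K)$.
\end{tb}

Thus every thick building of type $E_{10}$ over a number field has a strongly transitive group of automorphisms and is one half of a twin building.

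Let $Y_{n,j}(\K)$ be the point-line geometry formed by the objects of types ${\mathcal P}$ and ${\mathcal L}$ of the Kac-Moody building with diagram $Y_{n,j}$ over $\K$. In Section $6$ we deduce:

\begin{tc} Let $\K$ be algebraic over $\Q$ and let $\Gamma$ be a parapolar space which is locally $A_{n-1,j}(\K)$. Assume either that $j=3$ and $n\geq 7$, or that $j=4$, $n\geq 7$, $n\neq 8$ and $\Gamma$ satisfies the Weak Hexagon Axiom of \cite{ono}. Then $\Gamma$ is the quotient of $Y_{n,j}(\K)$ by a group of automorphisms.
\end{tc}

{\it Remarks}:

{\bf 1.} For spherical and affine $M$, Theorem $2$ follows from the work of Tits \cite{tsph}, \cite{taff}. For the other diagrams, the classification results known to us assume a twinning; see Tits \cite{ttwin}, M\"uhlherr and Ronan \cite{mr}, M\"uhlherr \cite{muh} and Bischof \cite{bis}. The closest is due to Devillers, M\"uhlherr and Van Maldeghem \cite{dmv}, who replace the twinning by a single codistance. This is still a global hypothesis, and $p$-adic affine buildings do not satisfy it \cite{mv}. We know of no earlier uniqueness theorem without such a hypothesis for any $M$ which is neither spherical nor affine.

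{\bf 2.} Triangles are excluded because buildings of type $\widetilde A_2$ admit free constructions \cite{ronfree}. When $M$ has circuits, splitness cannot be dropped. This is shown by the affine buildings over the twisted Laurent series fields $\K((t;\sigma))$, with $1\neq\sigma\in\Aut(\K)$.

{\bf 3.} In positive characteristic uniqueness fails even for trees, as the $p$-adic buildings of type $\widetilde E_8$ show. We do not settle the case of a general tree over a field of characteristic zero which is not algebraic, such as ${\mathbb R}$ or $\C$. Algebraicity enters only through Proposition \ref{conc}.

{\bf 4.} The complex in Section $3$ is the one introduced by Ronan and Smith \cite{rs}. Smith and V\"olklein \cite{sv} found that, for the adjoint module of $SL_3$, its homology detects the derivations of the field.

{\bf 5.} The idea of comparing Bott-Samelson varieties step by step, by means of a one-dimensional cohomology group, comes from Occhetta, Sol\'a Conde, Watanabe and Wi\'sniewski \cite{osww}. They used it to recognize finite-dimensional flag varieties among Fano manifolds. Grojnowski and Shepherd-Barron \cite{gsb} study such varieties in families. In both papers the algebraic structure is given, while here the main task is to construct it.

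\section{Preliminaries and definitions}

\subsection{Buildings}
Buildings are regarded as chamber systems over $I$, and isomorphisms preserve types; see \cite{ron}. Let $\wj=(j_1,\ldots,j_n)$ be a word in $I$. A {\it gallery of type $\wj$} is a sequence of chambers $(c_0,\ldots,c_n)$ such that $c_{m-1}$ and $c_m$ lie in a common $j_m$-panel. We allow {\it repetitions} $c_{m-1}=c_m$. The chamber $c_n$ is the {\it end} of the gallery.

Buildings are simply $2$-connected \cite{tloc}. This means that two galleries with the same first and last chambers are related by finitely many steps, each replacing a subgallery inside a residue of rank at most $2$ by another gallery of that residue with the same first and last chambers.

\subsection{Split buildings}
By a {\it flag variety} we mean the variety of Borel subgroups of a product of special linear groups over $\K$. Its $\K$-points form a building whose panels are projective lines over $\K$. Since $M$ has no triangles, the residues of rank $3$ of $\Delta$ have type $A_3$, $A_2\times A_1$ or $A_1^3$.

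A {\it $\K$-structure} on $\Delta$ assigns to each panel a bijection with $\PP^1(\K)$, given up to $PGL_2(\K)$. We require that each residue of rank at most $3$ has an isomorphism with the building of a flag variety which respects these data. We call $\Delta$ {\it split} if it has a $\K$-structure. By the fundamental theorem of projective geometry, each residue of rank at most $3$ is then the set of $\K$-points of a well defined variety, and its subresidues are subvarieties.

\begin{lem}\label{tree} If $M$ is a tree, every thick building of type $M$ over $\K$ is split.
\end{lem}

\begin{proof} The $\K$-structures on a residue of type $A_2$ or $A_3$ form one regular orbit of $\Aut(\K)$, and each is determined by its value on any one panel. Call a structure on an $i$-panel {\it admissible} if it is induced from the $\{i,j\}$-residue containing the panel, where $j$ is a neighbor of $i$. This does not depend on $j$, since $i$ and two of its neighbors span a diagram $A_3$.

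If $l\neq i$ is not a neighbor of $i$, the natural bijections between the $i$-panels of an $\{i,l\}$-residue preserve admissibility. This is seen in the $\{i,j,l\}$-residue, which has type $A_3$ or $A_2\times A_1$. Now take a residue of type $J$, with $|J|\leq 3$, and one of its panels for each connected component of $J$. It follows that any admissible structures on these panels extend uniquely to a $\K$-structure on the residue, admissible on every panel.

In particular, if $c$ and $c'$ are $l$-adjacent, their $\{i,l\}$-residue transports admissible structures from the $i$-panel of $c$ to that of $c'$. Transport around a closed gallery in an $\{l,m\}$-residue is trivial, as we see in the $\{i,l,m\}$-residue. By simple $2$-connectedness, transport does not depend on the gallery.

Fix a chamber. Since $M$ is a tree, we can choose admissible structures on its panels so that, for each edge $\{i,j\}$, those of types $i$ and $j$ come from the same $\K$-structure on the plane. Transport them to all chambers. The condition at $\{i,j\}$ survives each $l$-adjacency, as we see in the $\{i,j,l\}$-residue. The result is a $\K$-structure on $\Delta$.
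\end{proof}

\subsection{Pointed bundles and towers}
A {\it pointed line} is a projective line over $\K$ with a marked point. The complement of this point is an affine line whose space of translations is the cotangent line at the point. A {\it pointed bundle} on a variety $Y$ is a $\PP^1$-bundle with a section. It amounts to a line bundle $T$, the normal bundle of the section, together with a torsor under $T^{-1}$, the complement of the section. Such torsors are classified by $H^1(Y,T^{-1})$. Classes which differ by a factor in $\K^*$ give isomorphic pointed bundles.

A {\it tower} is a composite of finitely many pointed bundles. Each step adds to the Picard group a summand ${\mathbb Z}$ generated by the section. A tower over a flag variety is smooth and projective, and its $\K$-points are dense. A map defined on the $\K$-points therefore comes from at most one morphism; if it comes from one, we call it {\it regular}. We use the same letter for such a variety and for its set of $\K$-points.

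\subsection{Some properties of the Kac-Moody building}
Let $\alpha_i$, $\alpha_i^{\vee}$, $\omega_i$ and $s_i$ be the simple roots, simple coroots, fundamental weights and simple reflections attached to $M$, and set $\rho=\sum\omega_i$. The galleries of type $\wj=(j_1,\ldots,j_n)$ starting at the base chamber of $\Delta_M(\K)$ are the $\K$-points of the Bott-Samelson variety $Z_0(\wj)$. We use the following facts, which hold for all words in characteristic zero; see Kumar (Chapters $7$ and $8$ in \cite{kum}) and Mathieu \cite{mat}. Here and in Section $5$, line bundles are written additively.

\medskip
{\bf (K.1)} Omitting the last chamber gives a pointed bundle $p:Z_0(\wj i)\to Z_0(\wj)$, whose section repeats the last chamber. The divisors $D_m=\{c_{m-1}=c_m\}$ of $Z_0(\wj)$ have simple normal crossings.

\medskip
{\bf (K.2)} Each integral weight $\lambda$ gives a line bundle $L_\lambda$ on $Z_0(\wj)$, additive in $\lambda$. The normal bundle of the section in (K.1) is $L_{\alpha_i}$, and on $Z_0(\wj i)$ we have
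\begin{equation}\label{rec}
L_\lambda=p^*L_{s_i\lambda}+\langle\lambda,\alpha_i^\vee\rangle D_{n+1}.
\end{equation}

{\bf (K.3)} The canonical class of $Z_0(\wj)$ is $-D_1-\cdots-D_n-L_\rho$.

\medskip
{\bf (K.4)} If $\lambda$ is dominant, $L_\lambda$ is globally generated. There is a morphism $\theta$ from $Z_0(\wj)$ to a projective space, with $\theta^*\OO(1)=L_\rho$, such that two galleries have the same image if and only if they have the same end.

\subsection{Three theorems on homology and cohomology}

\begin{quoted}{\rm (Nomizu; see \cite{nom}, \cite{pic}).} Let $U$ be the group of rational points of a unipotent group over $\Q$, with Lie algebra ${\mathfrak u}$, and let $V$ be a finite-dimensional complex rational module. There is a natural isomorphism $H_*(U,V)\simeq H_*({\mathfrak u}\otimes_\Q\C,V)$, where $U$ is taken as an abstract group.
\end{quoted}

\begin{quoted}{\rm (Kostant \cite{kos}).} Let ${\mathfrak n}^-$ be the sum of the negative root spaces of a complex reductive Lie algebra, and let $V$ be a finite-dimensional irreducible module of highest weight $\lambda$. Then $H_a({\mathfrak n}^-,V)$ is the direct sum of one-dimensional spaces of weights $w(\lambda+\rho)-\rho$, where $w$ runs over the Weyl group elements of length $a$.
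\end{quoted}

\begin{quoted}{\rm (Kawamata and Viehweg; Theorem $9.1.18$ in \cite{laz}).} Let $L$ be a line bundle on a smooth projective variety $Z$ in characteristic zero. Assume that $L-K_Z$ is the sum of a nef and big $\Q$-divisor and a simple normal crossing $\Q$-divisor with coefficients in $[0,1)$. Then $H^a(Z,L)=0$ for $a>0$.
\end{quoted}

\section{The complex $C(R)$}

In this section $\K$ is algebraic over $\Q$. Let $G$ be a product of special linear groups, of rank $r$, let $R$ be its flag variety and let $V$ be an irreducible rational $G$-module. For a chamber $c$, let $V_c$ be the line fixed by the stabilizer of $c$. For a residue $Q$, set $V_Q=\sum_{c\in Q}V_c$. This is an irreducible module for the Levi quotient of the stabilizer of $Q$. Define
$$C^j(R)=\bigoplus_{\rk Q=j}V_Q,\qquad 0\leq j\leq r.$$
The differential $C^j\to C^{j+1}$ is given by the inclusions $V_Q\subseteq V_{Q'}$ for $Q\subset Q'$, with the usual alternating signs. For a set $\Omega$ of chambers, the summands $V_Q$ with $Q\cap\Omega\neq\emptyset$ form a subcomplex $C(\Omega)$. We call a complex {\it concentrated} if its cohomology vanishes in all degrees $j\geq 1$.

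\begin{prop}\label{conc} If $r\leq 3$, the complex $C(R)$ is concentrated.
\end{prop}

The complex is the union of the subcomplexes given by the chambers defined over the number fields in $\K$. So we may assume that $\K$ is a number field, of degree $d$. We extend the coefficients to $\C$ along an embedding of $\K$, and we treat groups of $\K$-points as abstract groups. The plan is to show that the highest nonzero cohomology group in positive degree would have no coinvariants under a maximal unipotent subgroup, although it would be a rational module.

Fix a chamber $c^-$ and let $U$ be the unipotent radical of its stabilizer. The orbits of $U$ on $R$ are the cells $\Omega_w$ of chambers at Weyl distance $w$ from $c^-$, for $w$ in the Weyl group $W$ of $G$. A nonempty union of cells is {\it open} if, together with $\Omega_w$, it contains $\Omega_{ws_i}$ whenever $\ell(ws_i)>\ell(w)$.

\begin{lem}\label{coinv} Let $\Omega$ be open and let $j\geq 1$. If $C(\Omega)$ has no cohomology in degrees above $j$, then the space of $U$-coinvariants of $H^j(C(\Omega))$ is zero.
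\end{lem}

\begin{proof} This space is $H^j$ of the derived tensor product $\C\otimes^{\mathbf L}_{\C[U]}C(\Omega)$. We show that the latter complex is concentrated, for all $G$ and all open $\Omega$.

\medskip
{\bf (i).} Let $\Omega$ be the big cell and take $c\in\Omega$. Let $V_J$ be the module of the $J$-residue of $c$ and let $U_J$ be the stabilizer of this residue in $U$. Then $C^j(\Omega)=\bigoplus_{|J|=j}\Ind_{U_J}^UV_J$. By Shapiro's lemma, our complex is computed by a spectral sequence whose first page consists of the groups $H_a(U_J,V_J)$, placed in total degree $|J|-a$.

Take the positive roots to be those of the stabilizer of $c$. By Nomizu's theorem we may replace $U_J$ by ${\mathfrak u}_J\otimes_\Q\C$. This is the negative part of a Levi subalgebra of the Lie algebra of $G(\C)^d$. Let $\lambda$ be the highest weight of $V$ as a module for this group. By Kostant's theorem, $H_a(U_J,V_J)$ has one line of weight $w(\lambda+\rho)-\rho$ for each $w\in (W_J)^d$ of length $a$.

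For $J\subseteq J'$, the standard complex $\bigwedge({\mathfrak u}_J\otimes_\Q\C)\otimes V_J$ is a direct summand of the one for $J'$. Indeed, it consists of the weight spaces whose weights differ from $\lambda$ by simple roots of types in $J$. So the induced maps on homology are injective and preserve weights.

Given $w\in W^d$, let $J(w)$ be the smallest $J$ with $w\in(W_J)^d$. The part of the first page belonging to $w$ is a cube of isomorphisms indexed by the sets $J\supseteq J(w)$. It is acyclic unless $|J(w)|=r$. In that case it lies in total degree $r-\ell(w)\leq 0$.

\medskip
{\bf (ii).} In general we use induction on the number of cells. Assume that there are at least two, and take $\Omega_w\subset\Omega$ with $\ell(w)$ minimal. Then $\Omega'=\Omega\setminus\Omega_w$ is open. Set $J=\{i\mid \ell(ws_i)<\ell(w)\}$. The residues meeting $\Omega$ but not $\Omega'$ are those which meet $\Omega_w$ and have type contained in $J$. Let $Q$ be such a residue of type $J$ and let $U_Q$ be its stabilizer in $U$. Then
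$$C(\Omega)/C(\Omega')=\Ind_{U_Q}^U C_Q,$$
where $C_Q$ is the complex of the big cell $Q\cap\Omega_w$ of $Q$, with module $V_Q$.

The image $\overline U$ of $U_Q$ in the Levi quotient is the maximal unipotent subgroup belonging to this big cell. The kernel $U'$ acts trivially on $C_Q$. By Nomizu's theorem, each $H_b(U',\C)$ has a finite filtration with trivial $\overline U$-modules as factors. Take derived coinvariants first under $U'$ and then under $\overline U$. We find that $\C\otimes^{\mathbf L}_{\C[U_Q]}C_Q$ is an iterated extension of copies of $\C\otimes^{\mathbf L}_{\C[\overline U]}C_Q$, with their degrees lowered by integers $b\geq 0$. It is concentrated by (i). The long exact sequence completes the induction.
\end{proof}

The complex of a product of groups is the tensor product of the complexes of the factors. So from now on let $G=SL(E)$ with $\dim E=r+1$. Residues correspond to flags of nonzero proper subspaces of $E$, and the differential deletes one member of a flag. For a hyperplane $H$, let $\Omega_H$ be the set of chambers whose point is not in $H$. Then $C(\Omega_H)$ is formed by the flags with no member contained in $H$.

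In the next two lemmas we assume that $r\geq 1$, and that the complexes $C(R)$ and $C(\Omega_H)$ are concentrated in all ranks below $r$, for all irreducible modules.

\begin{lem}\label{move} Let $H_1$ be a hyperplane of $H$. Let $C'\subseteq C(\Omega_H)$ be formed by the flags with no member $A$ such that $A\cap H\subseteq H_1$. For $j\geq 1$, both maps
$$H^j(C')\longrightarrow H^j(C(\Omega_H))\longrightarrow H^j(C(R))$$
are surjective.
\end{lem}

\begin{proof} It suffices to show that the two quotient complexes are concentrated.

A flag occurring in $C(R)/C(\Omega_H)$ has a largest member $A$ contained in $H$. Filter by $\dim A$. In the graded complex, the summand belonging to $A$ is a tensor product. One factor is formed by all the flags of $A$, the other by the flags of $E/A$ with no member in $H/A$. Both are concentrated by assumption.

A flag occurring in $C(\Omega_H)/C'$ has a largest member $A$ with $A\cap H\subseteq H_1$. Filter by $\dim A$ again. Here $A+H_1$ is a hyperplane, and a subspace $A'\supseteq A$ satisfies $A'\cap H\subseteq H_1$ exactly when $A'\subseteq A+H_1$. So the two factors are now formed by the flags of $A$ with no member in $A\cap H$, and by the flags of $E/A$ with no member in $(A+H_1)/A$. Both are concentrated by assumption.
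\end{proof}

Let $N$ be the group of transvections with axis $H$. After choosing a basis of $E/H$, we identify $N$ with the additive group of $H$.

\begin{lem}\label{unip} For $j\geq 1$, every element of $N$ acts locally unipotently on $H^j(C(\Omega_H))$ and on $H^j(C(R))$.
\end{lem}

\begin{proof} Let ${\mathfrak a}$ be the augmentation ideal of the commutative ring $\C[N]$ and let ${\mathfrak p}$ be any other prime ideal. Then $N_0=\{x\in N\mid x-1\in{\mathfrak p}\}$ is a proper subgroup of $N$. The sum of all the $\K$-subspaces contained in $N_0$ lies in $N_0$, hence in some hyperplane $H_1$ of $H$. Form the complex $C'$ of Lemma \ref{move}; it is stable under $N$.

Let $Q$ be a residue occurring in $C'$. Let $A$ be the smallest member of its flag, with $A=E$ for the empty flag. The subspace $A\cap H$ is not contained in $H_1$, so it has an element $x\notin N_0$. The transvection $x$ stabilizes every subspace containing $A$. Therefore it stabilizes $Q$, and a power of $x-1$ annihilates the summand $V_Q$. As $x-1\notin{\mathfrak p}$, the localization $C'_{\mathfrak p}$ is zero.

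By Lemma \ref{move}, both cohomology groups vanish after localization at ${\mathfrak p}$. So the annihilator of a class lies in no prime ideal other than ${\mathfrak a}$, and its radical contains ${\mathfrak a}$.
\end{proof}

Note that in any module on which the elements of $N$ act locally unipotently, every $N$-orbit spans a finite-dimensional space. Indeed, $x\mapsto\log x$ is a $\Q$-linear map into a space of commuting locally nilpotent operators, and $\dim_\Q N$ is finite.

\begin{proof}[{\bf Proof of Proposition \ref{conc}}] We prove by induction that $C(R)$ is concentrated for $r\leq 3$ and that $C(\Omega_H)$ is concentrated for $r\leq 2$. Since $\Omega_H$ is Zariski dense, the lines $V_c$ with $c\in\Omega_H$ span $V$. This settles $r\leq 1$.

\medskip
{\bf (i).} Consider $H^j(C(R))$ with $j\geq 1$. The group $G$ is a product of finitely many groups $N$. By Lemma \ref{unip}, each class therefore lies in a finite-dimensional $G$-submodule. On this submodule an elementary matrix acts by a polynomial in the rational coordinates of its parameter. The elements of the open Bruhat cell of $G$ are products of a fixed number of elementary matrices whose parameters are regular functions. So, after restriction of scalars from $\K$ to $\Q$, the action is regular on this cell and on its translates.

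Hence $H^j(C(R))$ is a rational module for a semisimple group, and so a direct sum of finite-dimensional irreducible modules. If it is not zero, it has nonzero $U$-coinvariants. Lemma \ref{coinv} and descending induction on $j$ show that it is zero.

\medskip
{\bf (ii).} Let $r=2$ and choose $c^-$ so that its flag contains $H$. Then $\Omega_H$ is stable under $U$. It is open, because a panel which meets it has at most one chamber outside it. We have $H^2(C(\Omega_H))=0$. If $\widetilde V$ is the cokernel of $C^0(\Omega_H)\to C^1(\Omega_H)$, there is an exact sequence
$$0\to H^1(C(\Omega_H))\to\widetilde V\to V\to 0.$$
So the elements of $N$ act locally unipotently on $\widetilde V$.

Fix a point $z$ outside $H$ and let $V_z$ be the module of its residue. The module of a line other than $H$ is spanned by its chambers in $\Omega_H$, and $N$ is transitive on the points outside $H$. Hence the image of $V_z$ generates $\widetilde V$ under $N$. Thus $\widetilde V$ is finite-dimensional, and a power of ${\mathfrak a}$ annihilates it.

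Write $U=NU_z$, with $U_z$ the stabilizer of $z$. As a $U_z$-module, ${\mathfrak a}^m\widetilde V/{\mathfrak a}^{m+1}\widetilde V$ is a quotient of $(N\otimes_\Q\C)^{\otimes m}\otimes V_z$. It follows that $U$ acts unipotently on $\widetilde V$, so every nonzero submodule has nonzero coinvariants. Lemma \ref{coinv} gives $H^1(C(\Omega_H))=0$.
\end{proof}

\section{The varieties of galleries}

In this section $\K$ is algebraic over $\Q$ and $\Delta$ is a building of type $M$ with a $\K$-structure. For a residue $R$ of rank at most $3$, let $Z(R,\wj)$ be the set of galleries of type $\wj$ starting in $R$. We prove Theorem $1$ in the following precise form.

\begin{ta} The sets $Z(R,\wj)$ are the sets of $\K$-points of towers over $R$, with the following properties.
\begin{itemize}
\item[(G.1)] $Z(R,\emptyset)=R$, and $Z(R,\wj i)\to Z(R,\wj)$ is a pointed bundle. Its fiber over a gallery ending in $c$ is the $i$-panel of $c$, pointed at $c$.
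\item[(G.2)] If $Q\subseteq R$ is a residue, then $Z(Q,\wj)=Q\times_RZ(R,\wj)$.
\item[(G.3)] If $l$ belongs to the type of $R$, then $Z(R,l)$ is the subvariety of $R\times R$ of pairs in a common $l$-panel, and $Z(R,l\wj)=Z(R,l)\times_RZ(R,\wj)$.
\item[(G.4)] Inserting a repetition gives a closed embedding $Z(R,\wa\wb)\to Z(R,\wa l\wb)$.
\end{itemize}
\end{ta}

We first show that algebraic structures glue in rank $3$. Let $R$ be a flag variety of rank $3$ and let $p:Y\to R$ be a tower. For a residue $Q$ set $Y_Q=p^{-1}(Q)$. Consider a family of vector spaces, affine spaces or pointed lines indexed by the $\K$-points of $Y$. An {\it algebraic structure} on the family is a bundle of the same kind on $Y$, together with identifications of its fibers with the members of the family. Two such structures are {\it equal} if the fiberwise identity is an isomorphism of bundles. A {\it piecewise structure} consists of algebraic structures over the varieties $Y_Q$, for all proper residues $Q$, compatible with inclusions. A section defined on the $\K$-points is {\it piecewise regular} if it is regular on each of these $Y_Q$.

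\begin{lem}\label{tors} Let $E$ be a vector bundle on $Y$.
\begin{itemize}
\item[a.] A piecewise regular section of $E$, or of an algebraic $E$-torsor, is regular.
\item[b.] Every piecewise $E$-torsor is induced by an algebraic $E$-torsor.
\end{itemize}
\end{lem}

\begin{proof} Call $E$ {\it good} if (a) holds for the sections of $E$ and (b) holds.

\medskip
{\bf (i).} It suffices to show that every $E$ is a subbundle of a good bundle $F$. Indeed, (a) then holds for all vector bundles. It also holds for torsors, since an $E$-torsor is the inverse image of the section $1$ in an extension of $\OO_Y$ by $E$.

For (b), let $\TT$ be a piecewise $E$-torsor. The induced $F$-torsor $\TT_F$ has an algebraic structure. The subfamily $\TT\subseteq\TT_F$ defines a piecewise regular section of the $F/E$-torsor $\TT_F/E$. This section is regular by (a). Its inverse image in $\TT_F$ is the required structure on $\TT$.

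\medskip
{\bf (ii).} Let $Y=R$ and let $L$ be an ample line bundle. By the Borel-Weil-Bott theorem there is an irreducible module $V$ such that $H^0(Q,L)=V_Q^*$ and $H^1(Q,L)=0$ for all residues $Q$. Dualizing Proposition \ref{conc} gives an exact sequence
$$0\to H^0(R,L)\to\prod_{\rk Q=2}H^0(Q,L)\to\prod_{\rk Q=1}H^0(Q,L)\to\prod_{c\in R}L_c.$$
Exactness at the first product gives (a) for $L$.

Given a piecewise $L$-torsor, choose a regular section on each residue of rank $2$. Each panel lies in two such residues, and the differences of the sections form a cocycle in the second product. By exactness we can adjust the sections so that they agree on all panels. They then give a piecewise regular section over $R$, which identifies the torsor with $L$. So $L$ is good. Every vector bundle is a subbundle of some $L^{\oplus m}$, and the lemma follows for $Y=R$.

\medskip
{\bf (iii).} For general $Y$, embed $E$ in $F=L^{\oplus m}$, with $L$ so ample that its higher direct images under $p$ vanish. Since $p$ is flat and projective, $p_*F$ is a vector bundle. Both its formation and this vanishing are preserved by base change. A piecewise regular section of $F$ gives one of $p_*F$, so it is regular by (ii).

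Let $\TT$ be a piecewise $F$-torsor. Its spaces of regular sections over the fibers $Y_c$ form a piecewise $p_*F$-torsor on $R$. This has an algebraic structure by (ii). Pull it back to $Y$ and push it out along $p^*p_*F\to F$. Evaluation of sections identifies the result with $\TT$. So $F$ is good.
\end{proof}

\begin{prop}\label{glue} Every piecewise structure on a family of pointed lines over $Y$ is induced by a unique algebraic structure.
\end{prop}

\begin{proof} The tangent lines at the marked points form a piecewise line bundle $T$. If the tower has $n$ steps, then $\Pic Y_Q=\Pic Q\oplus{\mathbb Z}^n$. The group $\Pic Q$ is free, with the degrees on the panels of each type as coordinates.

The component of the class of $T$ in ${\mathbb Z}^n$ does not depend on $Q$, since $R$ is connected. For each type $l$, the degree of the other component on an $l$-panel is also constant. Indeed, any two $l$-panels are joined by a chain of $l$-panels in which consecutive terms share a residue of rank $2$. So there is a line bundle $L$ on $Y$ such that $T\otimes L^{-1}$ is trivial on $Y_Q$ for every proper $Q$.

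The lines $H^0(Y_Q,T\otimes L^{-1})$ form a local system on the simplicial building of $R$. This complex is simply connected, because $R$ has rank $3$. Hence $T\otimes L^{-1}$ has a piecewise regular section without zeros, which identifies $T$ with $L$. Now apply Lemma \ref{tors}(b) to the complements of the marked points.

For uniqueness, take two algebraic structures inducing the given one. By Lemma \ref{tors}(a), the identity between their normal bundles is regular in both directions. The identity between their torsors is then a piecewise regular section of the difference torsor, so it is regular too.
\end{proof}

\begin{proof}[{\bf Proof of Theorem 1}] Assume that the varieties have been constructed for all words of length at most $n$, and that (G.1)--(G.4) hold whenever only such words are involved. Let $\wj$ have length $n$ and let $i\in I$.

Let $Q$ be a residue of type $J$, with $|J|\leq 2$. If $n=0$, define $Z(Q,i)$ inside the square of the flag variety of type $J\cup\{i\}$ which contains $Q$. If $\wj=l\wh$, let $Q^+$ be the residue of type $J\cup\{l\}$ containing $Q$, and set
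\begin{equation}\label{def}
Z(Q,l\wh i)=Z(Q,l)\times_{Q^+}Z(Q^+,\wh i).
\end{equation}
The right side is defined, since $Q^+$ has rank at most $3$ and $\wh i$ has length $n$. By (G.2) and (G.3) for $l\wh$, it is a pointed bundle over $Z(Q,\wj)$ with the required fibers. By (G.2) for $\wh i$, it does not change if $Q^+$ is replaced by a larger residue of rank at most $3$. So these bundles are compatible with inclusions between the residues $Q$.

For $R$ of rank $3$ we have thus obtained a piecewise structure over the tower $Z(R,\wj)$. Define $Z(R,\wj i)$ by Proposition \ref{glue}. Then (G.1) and (G.2) hold. In rank at most $2$, (G.3) holds by definition. In rank $3$, its two sides are algebraic structures on the same family of pointed lines, and they agree over all proper residues. They are equal by uniqueness.

It remains to prove (G.4) when $\wa l\wb$ has length $n+1$. If $\wb$ is empty, the map is the section. So let $\wb=\wb' i$, and first let $R$ have rank at most $2$. If $\wa$ is empty, the claim follows by restricting \eqref{def} to the section of $Z(R,l)$. Otherwise \eqref{def} shows that the map is a base change of the embedding obtained by dropping the first letter of $\wa$.

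Now let $R$ have rank $3$. Restrict the pointed bundle $Z(R,\wa l\wb' i)$ to the subvariety $Z(R,\wa\wb')$ of its base. By the previous case, the restriction agrees with $Z(R,\wa\wb' i)$ over every proper residue. The two are equal by uniqueness, and (G.4) follows.
\end{proof}

Repeated use of (G.2) and (G.3) gives two further properties. Let $c$ and $e$ be chambers.

\medskip
{\bf (G.5)} The fiber of $Z(c,\wa\wb)\to Z(c,\wa)$ over a gallery ending in $e$ is the variety $Z(e,\wb)$.

\medskip
{\bf (G.6)} Let $Q$ be a residue of rank at most $3$ containing $e$, and let the letters of $\wb$ belong to its type. Then $Z(e,\wb)\to Q$ is the usual Bott-Samelson morphism, and $Z(e,\wb\wh)=Z(e,\wb)\times_QZ(Q,\wh)$ for every word $\wh$.

\section{The proof of Theorem $2$}

We keep the hypotheses of Section $4$. We first identify the varieties of galleries of $\Delta$ with those of $\Delta_M(\K)$, and then pass from galleries to chambers. For finite diagrams, the uniqueness argument in the first two lemmas goes back to \cite{osww}.

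\begin{lem}\label{one} Let $Z=Z_0(\wj)$ and $i\in I$. Then $\dim H^1(Z,L_{-\alpha_i})\leq 1$. If $i$ does not occur in $\wj$, this space is zero.
\end{lem}

\begin{proof} Let $\wj$ have length $n$. At each step of the tower the section is relatively ample. So there are rational numbers $0<\varepsilon_m<1$ such that $A=\sum\varepsilon_mD_m$ is ample. Set $B=\sum(1-\varepsilon_m)D_m$.

For dominant $\lambda$, (K.3) gives $L_\lambda-K_Z=B+(A+L_{\lambda+\rho})$. Hence $H^1(Z,L_\lambda)=0$ by the Kawamata-Viehweg theorem. If $i$ does not occur in $\wj$, then $L_{\omega_i}$ is trivial by \eqref{rec}. So $L_{-\alpha_i}=L_{2\omega_i-\alpha_i}$, and $2\omega_i-\alpha_i$ is dominant. This proves the second assertion.

In general, let $p:Z'=Z_0(\wj i)\to Z$ have section $D'$, and write $L'_\lambda$ for the line bundles on $Z'$. Set $F=p^*L_{-\alpha_i}+D'$. By \eqref{rec} we have $F=L'_{\alpha_i}-D'$, so (K.3) gives
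$$F-K_{Z'}=p^*B+(p^*A+L'_{\rho+\alpha_i}).$$
Since $M$ is simply laced, $\rho+\alpha_i$ is dominant. Both terms in parentheses are therefore nef. Their sum is big, because $(p^*A)^n\cdot L'_{\rho+\alpha_i}=3A^n>0$. Hence $H^1(Z',F)=0$.

By (K.2), $F$ is trivial on $D'$. The exact sequence
$$0\to p^*L_{-\alpha_i}\to F\to\OO_{D'}\to 0$$
shows that $H^1(Z,L_{-\alpha_i})=H^1(Z',p^*L_{-\alpha_i})$ is a quotient of $H^0(\OO_{D'})=\K$.
\end{proof}

Fix a chamber $c$ of $\Delta$ and an infinite word $i_1,i_2,\ldots$ in which every letter of $I$ occurs infinitely often. Set $\wi_n=(i_1,\ldots,i_n)$.

\begin{lem}\label{iso} There are isomorphisms $\Phi_n:Z(c,\wi_n)\to Z_0(\wi_n)$, for $n\geq 0$, which commute with the projections and with the sections.
\end{lem}

\begin{proof} On $Z(c,\wj)$, let $T_i$ be the normal bundle of the section of $Z(c,\wj i)$. Consider $T_i$ on the bundle $p:Z(c,\wj l)\to Z(c,\wj)$, with section $D$. By (G.4) it restricts to $T_i$ on $D$. By (G.5) and (G.6), its degree on a fiber can be computed in a flag variety of type $\{i,l\}$, and it equals $a=\langle\alpha_i,\alpha_l^\vee\rangle$. Therefore
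$$T_i=p^*(T_i-aT_l)+aD.$$
This is the recursion \eqref{rec} for $L_{\alpha_i}$. So, once $\Phi_0,\ldots,\Phi_n$ have been constructed, $\Phi_n^*L_{\alpha_i}\simeq T_i$ for all $i$.

Let $i=i_{n+1}$. The next steps of the two towers are now given by two classes in $H^1(Z_0(\wi_n),L_{-\alpha_i})$. If $i$ does not occur in $\wi_n$, both are zero. Otherwise restrict to the curve of galleries which can move only at one chosen occurrence of $i$. Over this curve each bundle is $\PP^1\times\PP^1$, with the diagonal as its section. No section is disjoint from the diagonal, so both classes are nonzero. By Lemma \ref{one} they are proportional. In either case the pointed bundles are isomorphic, and we obtain $\Phi_{n+1}$.
\end{proof}

Let $Z_\infty$ be the union of the sets $Z(c,\wi_n)$ along the sections. The maps $\Phi_n$ define a map $\Phi$ on $Z_\infty$.

\begin{lem}\label{end} If $z,z'\in Z_\infty$ have the same end, so do $\Phi(z)$ and $\Phi(z')$.
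\end{lem}

\begin{proof} Call $z$ and $z'$ {\it close} if they agree before and after some interval of positions, and within this interval both move only at letters from a set $J$ with $|J|\leq 2$.

Two ways of placing the same gallery along the infinite word are joined by a chain of close pairs. Indeed, both can be carried to a common distant placement by shifting one step at a time, beginning with the last. Two galleries which differ inside a residue of rank at most $2$ have close placements. By simple $2$-connectedness we may therefore assume that $z$ and $z'$ are close.

Then both lie in $Z(c,\wa\wb\wh)$ for a subword $\wa\wb\wh$ of the infinite word, where $\wb$ is a word in $J$. They have the same $\wa$-part, ending in a chamber $e$. They also have the same $\wh$-part, starting at a chamber $e'$ of the $J$-residue $Q$ of $e$. Since $\Phi$ respects the divisors $D_m$, it restricts by (G.4) to an isomorphism of towers $Z(c,\wa\wb\wh)\to Z_0(\wa\wb\wh)$. By (G.5) and (G.6), the galleries with the given $\wa$-part and $\wh$-part form a closed subscheme $X$, isomorphic to the fiber of $Z(e,\wb)\to Q$ over $e'$.

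This fiber is geometrically connected, by induction on the length of $\wb$. Indeed, a fiber for $\wb' l$ is the inverse image of an $l$-panel in $Z(e,\wb')$. The image of $Z(e,\wb')$ is a Schubert variety, and such a variety meets a panel in the empty set, a point or the whole panel.

We claim that $\Phi^*L_\rho$ is trivial on $X$. By \eqref{rec}, $L_\rho$ is the sum of a combination of the divisors $D_m$ at the positions of $\wh$ and the pullback of some $L_\mu$ from $Z_0(\wa\wb)$. On $Z(e,\wb\wh)$, the first term comes from $Z(Q,\wh)$, where $X$ maps to a point. On $Z(e,\wb)$, the second term is the combination of the divisors at the positions of $\wb$ prescribed by \eqref{rec}. The same formula holds for the flag variety $Q$. So this term is the pullback of the line bundle on $Q$ of degrees $\langle\mu,\alpha_j^\vee\rangle$, $j\in J$. As $X$ also maps to a point of $Q$, the claim follows.

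Hence the morphism $\theta\circ\Phi$ is constant on $X$, and (K.4) gives the conclusion.
\end{proof}

\begin{proof}[{\bf Proof of Theorem 2}] {\bf a.} Every chamber of $\Delta$ is the end of some $z\in Z_\infty$. By Lemma \ref{end}, sending it to the end of $\Phi(z)$ defines a map $f:\Delta\to\Delta_M(\K)$. Given $i\in I$, we can regard $z$ as a point of some $Z(c,\wi_n)$ with $i_{n+1}=i$. Since $\Phi_{n+1}$ is bijective on the fiber over $z$, the map $f$ sends each $i$-panel bijectively onto an $i$-panel.

As $\Delta_M(\K)$ is connected, $f$ is surjective. Two distinct chambers of $\Delta$ are joined by a gallery of nonempty reduced type without repetitions. Its image is a gallery of the same kind, so it joins distinct chambers. Thus $f$ is an isomorphism. The assertion about trees follows from Lemma \ref{tree}.

\medskip
{\bf b.} If $\K$ has characteristic $p>0$, let ${\mathbb D}$ be the field of fractions of a Cohen ring of $\K$; it has characteristic zero. If $\K$ has characteristic zero and is not algebraic, it has a derivation $\partial\neq 0$. In this case let ${\mathbb D}$ be the noncommutative division ring of Laurent series in $t^{-1}$ with $ta=at+\partial a$ for $a\in\K$. In both cases ${\mathbb D}$ is complete for a discrete valuation with residue field $\K$, and conjugation by a uniformizer $\pi$ is trivial on the residue field.

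Let $\Delta$ be the building of homothety classes of lattices in ${\mathbb D}^4$. Its diagram $M=\widetilde A_3$ is a square. The residue of a lattice $\Lambda$ is the projective space of $\Lambda/\pi\Lambda$. Homotheties induce $\K$-linear maps between these quotients, so $\Delta$ is split. The building at infinity determines ${\mathbb D}$ up to isomorphism or anti-isomorphism \cite{taff}. For $\Delta_M(\K)$ it gives the field $\K((t))$. So the two buildings are not isomorphic.
\end{proof}

\section{The proof of Theorem $3$}

We use the following result, which holds over any field.

\begin{quoted}{\rm (Onofrei; Theorem $3$ and Section $7$ in \cite{ono}).} Let $\Gamma$, $n$ and $j$ satisfy the geometric hypotheses of Theorem $3$. There is a connected chamber system ${\mathcal C}$ with diagram $Y_{n,j}$ whose residues of cotypes ${\mathcal P}$ and ${\mathcal L}$ form a geometry isomorphic to $\Gamma$. The residues of cotype ${\mathcal P}$ are buildings of projective spaces over $\K$. The universal $2$-cover of ${\mathcal C}$ is a building.
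\end{quoted}

\begin{proof}[{\bf Proof of Theorem 3}] Let $\Delta\to{\mathcal C}$ be the universal $2$-cover and let $\Pi$ be its group of deck transformations, so that ${\mathcal C}=\Delta/\Pi$. A $2$-covering is an isomorphism on residues of rank $2$. Hence $\Delta$ is thick and contains projective planes over $\K$. Its diagram is a tree with a branch node, so $\Delta$ is over $\K$. By Theorem $2$ it is the Kac-Moody building.

The residues of ${\mathcal C}$ of a given cotype correspond to the $\Pi$-orbits on the residues of $\Delta$ of that cotype. Two of them meet exactly when they have representatives which meet. Taking the cotypes ${\mathcal P}$ and ${\mathcal L}$, we obtain $\Gamma\simeq Y_{n,j}(\K)/\Pi$.
\end{proof}

\end{document}
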